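\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newenvironment{claim}{\par\smallskip\noindent\underline{Claim:}\ }{\par\smallskip}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}\ }{\hfill$\blacksquare$\par\smallskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title[Arbitrarily Long Factorizations of Fibered Dehn Twists]{Arbitrarily Long Factorizations of Fibered Dehn Twists in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the lengths of factorizations of the fibered Dehn twist on an affine surface of degree $k$ in $\C^3$ into right-handed Dehn twists along Lagrangian spheres. Acu and Avdek found a factorization of length $k(k-1)^3$. We show that there are arbitrarily long factorizations when $k\geq 288$. For large $k$, we realize every even length above $(1-\epsilon)k(k-1)^3$, where $\epsilon>0$ is independent of $k$. We also deduce that the link of an isolated hypersurface singularity in $\C^4$ of multiplicity at least $288$ has Stein fillings with arbitrarily large third Betti number.
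\end{abstract}

\maketitle

\section{Introduction}

Through Giroux's correspondence between contact structures and open books, a factorization of a symplectomorphism into $N$ right-handed Dehn twists gives a Stein filling of a contact manifold, and $N$ determines the Euler characteristic of the filling. When the page is a surface, a single symplectomorphism can have factorizations with $N$ arbitrarily large. This was discovered by Baykur and Van Horn-Morris \cite{BV}. Dalyan, Korkmaz and Pamuk \cite{DKP} and Baykur, Monden and Van Horn-Morris \cite{BMV} later found such factorizations of boundary twists.
\smallskip

Less is known for pages of higher dimension. Oba \cite{O1} and Zhou \cite{Z} constructed contact manifolds with infinitely many Stein fillings, but the Euler characteristic is constant in each of their families. Lazarev \cite{L} obtained any finite number of fillings with distinct Euler characteristics. Oba \cite{O2} found a relation between four and six Dehn twists on a Weinstein $4$-manifold. Avdek \cite{Av} found a symplectomorphism in dimension four with factorizations of five different lengths, and proved that relations of unequal length exist in every dimension. To our knowledge, no symplectomorphism in dimension at least four was known to have arbitrarily long factorizations, and no contact manifold of dimension at least five was known to have Stein fillings of unbounded Euler characteristic.
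\smallskip

Our examples are fibered Dehn twists. Suppose that the boundary of a Liouville domain is of Boothby-Wang type, so that its Reeb flow is a free circle action. The \emph{right-handed fibered Dehn twist} $\Phi_\partial$ is supported in a collar of the boundary, and it moves points along the circle action by an angle which decreases from $2\pi$ to $0$ across the collar. Acu and Avdek \cite{AA} considered the link of a homogeneous polynomial of degree $k$ on $\C^{n+1}$ with an isolated singularity. They showed that it has an open book with monodromy $\Phi_\partial$, and that $\Phi_\partial$ is a product of $k(k-1)^n$ right-handed Dehn twists. For $n=2$ and $k\geq5$, arbitrarily long factorizations of this map exist by \cite{BMV}.
\smallskip

Our goal is to find the other possible lengths when $n=3$. The page is then the complement of a transverse plane section in a smooth surface of degree $k$ in $\CP^3$. Such pairs form a connected family, so we may take the page to be the Milnor fiber $F_k$ of $x^k+y^k+w^k$. All relations below hold up to symplectic isotopy relative to the boundary.

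\begin{theorem}\label{main}
Let $\Phi_\partial$ be the right-handed fibered Dehn twist on the $4$-dimensional Weinstein domain $F_k$.
\begin{enumerate}
\item If $k\geq 288$, then for every $m\geq0$ the map $\Phi_\partial$ is a product of
\[ k(k-1)^3+224m \]
right-handed Dehn twists along Lagrangian spheres.
\item There are constants $k_1$ and $\epsilon>0$ with the following property. If $k\geq k_1$ and $N\geq(1-\epsilon)k(k-1)^3$, then $\Phi_\partial$ is a product of exactly $N$ right-handed Dehn twists along Lagrangian spheres if and only if $N$ is even.
\end{enumerate}
\end{theorem}

The case $m=0$ is the relation of \cite{AA}. For large $k$, that relation is therefore neither the shortest nor the longest. The long factorizations give the following fillings.

\begin{corollary}[Large Stein fillings]\label{fillings}
For $k\geq288$ and $m\geq0$, the link of a homogeneous polynomial of degree $k$ on $\C^4$ with an isolated singularity has a Stein filling homotopy equivalent to a bouquet of $(k-1)^4+224m$ three-spheres. More generally, the link of any isolated hypersurface singularity in $\C^4$ of multiplicity at least $288$ has Stein fillings with arbitrarily large third Betti number.
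\end{corollary}

The extra Dehn twists come from a relation on a much smaller domain. Let $W_d$ be the Weinstein domain given by the complement of a smooth anticanonical curve in the del Pezzo surface of degree $d$, where $d=6$ or $7$.

\begin{theorem}[Positive commutators]\label{commutator}
The fibered Dehn twist $\Phi_\partial$ on $W_7$ is a product of four right-handed Dehn twists, and there are symplectomorphisms $g,h$ of $W_7$, equal to the identity near the boundary, such that
\[ \Phi_\partial^{56m}=[g^m,h] \qquad \text{for all } m\in\mathbb{Z}. \]
\end{theorem}

The idea of using a positive word all of whose powers are commutators comes from the case of surfaces \cite{BKM, BV, DKP}. Our way of rewriting a commutator in terms of a displacing map is due to Burago, Ivanov and Polterovich \cite{BIP}, and part (2) of Theorem \ref{main} uses Oba's relation. Theorem \ref{commutator} was suggested by Looijenga's use of theta functions for simple elliptic singularities \cite{Lo} and by the Lagrangian translations and nodal slide recombinations of Hacking and Keating \cite{HK}; our proof uses neither. We prove nothing for $n\geq4$, we do not determine the shortest factorization, and we have not tried to optimize the constants.
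\medskip

\noindent\textbf{Plan of the Paper}
\begin{itemize}
\item Section \ref{prelim} collects the known results that we use.
\item Section \ref{bw} obtains commutators from families of Boothby-Wang bundles and proves Theorem \ref{commutator}.
\item Section \ref{proofs} embeds $W_7$ in a Milnor fiber and absorbs its commutators into the monodromy. This proves Theorem \ref{main}(1) and Corollary \ref{fillings}.
\item Section \ref{large} treats large $k$ and proves Theorem \ref{main}(2).
\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Positive Words}
For a Liouville domain $W$, let $\G(W)$ be the group of isotopy classes of symplectomorphisms that are the identity near $\partial W$. The Liouville flow identifies it with the compactly supported symplectic mapping class group of the completion. A deformation of Liouville domains induces a symplectomorphism of completions preserving the Liouville forms outside a compact set, and hence identifies these groups.

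We write $W\hookrightarrow W'$ if a domain deformation equivalent to $W$, such as a rescaled copy, embeds symplectically in the interior of $W'$. Extension by the identity then gives a homomorphism $\G(W)\to\G(W')$ taking Dehn twists to Dehn twists. We omit it from the notation. Our convention is $[g,h]=ghg^{-1}h^{-1}$.

\begin{definition}
A \emph{positive word} $R$ of \emph{length} $|R|=N$ is a product of $N$ right-handed Dehn twists along Lagrangian spheres. These twists are its \emph{letters}.
\end{definition}

A conjugate of a Dehn twist is a Dehn twist. Thus, if $R$ is positive and $\psi\in\G(W)$, then
\begin{equation}\label{shuffle}
(\psi R)^j=\psi^jR', \qquad R'=(\psi^{1-j}R\psi^{j-1})\cdots(\psi^{-1}R\psi)\,R,
\end{equation}
and $R'$ is positive of length $j|R|$. Twists along spheres which meet transversely in one point satisfy the braid relation, so they are conjugate. A class with representatives supported in arbitrarily thin collars of $\partial W$, such as $\Phi_\partial$, is central.

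\subsection{Milnor Fibers}
Let $f$ be a polynomial on $\C^3$ with an isolated singularity at $0$. Denote its Milnor fiber, Milnor number and symplectic monodromy by $M_f$, $\mu(f)$ and $\phi_f\in\G(M_f)$. We use the following facts; see \cite[Section 9]{K1} for (M1) and (M3), and \cite[Section 4c]{S1} or \cite{AA} for (M2).

\begin{itemize}
\item[(M1)] Up to deformation, $M_f$ depends only on $f$ up to a holomorphic change of coordinates. The monodromy $\phi_f$ is the product of the twists along a distinguished basis of $\mu(f)$ vanishing cycles, and these cycles form a basis of $H_2(M_f;\mathbb{Z})$. We call a twist \emph{vanishing} if it is conjugate in $\G(M_f)$ to a letter of such a word.

\item[(M2)] Suppose that $f$ is weighted homogeneous of degree $d$ with weights $d_j$. Take
\[ M_f=\{z \mid f(z)=\delta\,\kappa(z),\ |z|\leq1\}, \]
where $\delta\neq0$ is small and $\kappa$ is a radial cutoff equal to $1$ for $|z|\leq\frac13$ and to $0$ for $|z|\geq\frac23$. Then $\phi_f$ has a representative which equals $(z_j)\mapsto(e^{2\pi i d_j/d}z_j)$ outside an arbitrarily thin collar of the boundary. In particular, $\phi_f^d$ is central. On $F_k$ we have $\phi_f^k=\Phi_\partial$.

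\item[(M3)] Suppose that a small deformation of $f$ has singular points of types $f_1,\dots,f_r$ on its zero level. Their Milnor fibers lie disjointly in a nearby smooth level, which parallel transport identifies with $M_f$. Distinguished bases of the $M_{f_i}$ together extend to one of $M_f$. Hence these embeddings take vanishing twists to vanishing twists, and for a suitable path of transport
\[ \phi_f=\phi_{f_1}\cdots\phi_{f_r}R, \]
where $R$ is positive of length $\mu(f)-\sum\mu(f_i)$.
\end{itemize}

We write $M_{a,b}$ for the Milnor fiber of $x^a+y^a+u^b$, so that $F_k=M_{k,k}$. We write $\Sigma_a$ for the Milnor fiber of $x^a+y^a$, a surface of genus $g_a=\frac12(a-1)(a-2)$ with $a$ boundary components.

\subsection{Lefschetz Pencils and Fibrations}
The following theorem is due to Auroux and Gompf; see \cite[Theorem 2.7]{O2} and \cite[Section 2.4]{Av}.

\begin{theorem}\label{pencil}
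Let $Y$ be a smooth projective threefold, $X$ a smooth hyperplane section of $Y$, and $E$ a smooth hyperplane section of $X$. The fibered Dehn twist on $X\setminus E$ is the product of the twists along the vanishing cycles of a Lefschetz pencil on $Y$. Their number is $2\chi(X)-\chi(Y)-\chi(E)$.
\end{theorem}

Let $\Sigma$ be a compact connected oriented surface with boundary, and let $e_1,\dots,e_\ell$ be homologically nontrivial simple closed curves on it. Denote by $|\Sigma;e_1,\dots,e_\ell|$ the Weinstein total space of the Lefschetz fibration over the disk with these vanishing cycles. It is obtained from $\Sigma\times D^2$ by attaching $\ell$ Weinstein $2$-handles. We use the following standard facts \cite{GP, Pl, S2}.

\begin{itemize}
\item[(L1)] Up to deformation, the total space depends only on the isotopy classes of the curves, and it is unchanged by Hurwitz moves. Every Weinstein $4$-domain has this form. One can also arrange that a given Legendrian knot in its boundary is a homologically nontrivial curve $e$ on a page. Appending $e$ to the list then attaches a Weinstein handle along the knot.

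\item[(L2)] If two consecutive curves agree, their thimbles form a Lagrangian \emph{matching sphere}. It is isotopic to the union of the cocore of the first handle and the core of the second.

\item[(L3)] The first Chern class is represented by the cochain whose value on the $i$-th handle is the winding number of $e_i$ in a framing of $\Sigma$ \cite[Proposition 2.3]{Go}. A change of framing adds an arbitrary coboundary. So $c_1=0$ if and only if some framing gives every $e_i$ winding number zero.

\item[(L4)] Let $\mathbf v=(v_1,v_2,\dots)$ be a distinguished basis of vanishing cycles on $\Sigma_a$. Projection to $u$, after Morsifying $x^a+y^a$, gives $M_{a,b}=|\Sigma_a;\mathbf v^b|$, where the list $\mathbf v$ is repeated $b$ times. The thimbles of $v_1$ in two consecutive copies of $\mathbf v$ form a member of a distinguished basis of $M_{a,b}$. This is Gabrielov's description; see \cite[Section 2]{K2}.
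\end{itemize}

The Hamiltonian vector field of $x^a+y^a$ frames $\Sigma_a$. Let $\Gamma_a$ be the mapping class subgroup generated by the twists along the $v_i$. The set of all vanishing cycles is a single $\Gamma_a$-orbit, so \cite[Theorem B]{PS} has the following special case.

\begin{theorem}[Portilla Cuadrado--Salter]\label{pcs}
If $a\geq5$, then every nonseparating simple closed curve on $\Sigma_a$ of winding number zero is isotopic to $\gamma(v_1)$ for some $\gamma\in\Gamma_a$.
\end{theorem}

\begin{theorem}[Kawazumi \cite{Ka}]\label{kawazumi}
Two framings of a compact connected oriented surface of genus at least $2$ with nonempty boundary are related by a diffeomorphism and a homotopy if they have the same winding number on each boundary component and, in case all these numbers are odd, the same Arf invariant.
\end{theorem}

Here the Arf invariant is $\sum(\omega_i+1)(\omega_i'+1)$ modulo $2$, where $\omega_i,\omega_i'$ are the winding numbers of a geometric symplectic basis.

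\section{Commutators from Boothby-Wang Bundles}\label{bw}

\subsection{Families over a Torus}
By the Moser and Gray arguments, a smooth family of Liouville domains has monodromy in $\G(W)$ once its boundary is trivialized as a bundle of contact manifolds. Over a circle, changing this trivialization by the Reeb loop of a Boothby-Wang boundary multiplies the monodromy by $\Phi_\partial^{\pm1}$. This description of the fibered twist is due to Biran and Giroux; see \cite{Gi}.

\begin{lemma}\label{torus}
Let $\mathcal X\to B$ be a smooth projective family of surfaces over an elliptic curve, and let $\mathcal D\subset\mathcal X$ be a divisor which is ample on every fiber. Suppose that $\mathcal D\cong E\times B$ over $B$, where $E$ is a smooth connected curve, and that the normal bundle of $\mathcal D$ is $L_E\boxtimes L_B$. Let $W$ be the Liouville domain given by the complement of $\mathcal D$ in one fiber. Then $\Phi_\partial^{\deg L_B}$ is a commutator in $\G(W)$.
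\end{lemma}

\begin{proof}
Choose a Hermitian metric on $\mathcal O(\mathcal D)$ with positive curvature on every fiber $X_t$, and a section $s$ defining $\mathcal D$. For small $\eta>0$, the sets $X_t\cap\{\|s\|\geq\eta\}$, with the Liouville forms of the potential $-\log\|s\|$, are a smooth family of Liouville domains over $B$.

Up to a constant factor, these forms are pulled back from the connection form by $s/\|s\|$. They therefore extend smoothly to the real oriented blow-up along $\mathcal D$. As $\eta\to0$, the boundary contact structures converge smoothly to Boothby-Wang structures on the circle bundles of $L_E\otimes(L_B)_t$. Connections with positive curvature form a convex set. Hence Gray's theorem with parameters identifies the bundle of contact boundaries with
\[ S(L_E)\times_{S^1}S(L_B)\longrightarrow B. \]
Here $S(\cdot)$ denotes the circle bundle, $S(L_E)$ has a fixed Boothby-Wang form, and $S^1$ acts on it by the Reeb flow.

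Let $D\subset B$ be an open disk. A trivialization of $L_B$ over $B\setminus D$ trivializes the boundary bundle there. The monodromy around $\partial D$ is then the commutator of the monodromies along two generators of $\pi_1(B\setminus D)$. If we instead use a trivialization of $L_B$ over $\overline D$, the monodromy around $\partial D$ is trivial. The two boundary trivializations differ along $\partial D$ by $\pm\deg L_B$ times the Reeb loop. Thus $\Phi_\partial^{\pm\deg L_B}$ is a commutator. The sign does not matter, since the inverse of a commutator is a commutator.
\end{proof}

\subsection{Proof of Theorem \ref{commutator}}
The del Pezzo surface $X$ of degree $7$ is the blow-up of a smooth quadric $Q$ at one point. Its smooth anticanonical curves form a connected family, so $(W_7,\Phi_\partial)$ does not depend on the choice of curve.

Embed the blow-up $Y$ of $\CP^3$ at a point by the quadrics through that point. Then $X$ is a hyperplane section of $Y$, with its anticanonical polarization. By Theorem \ref{pencil}, $\Phi_\partial$ is a positive word of length $2\cdot5-6-0=4$.
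\smallskip

Now fix a smooth anticanonical curve $E\subset Q$ and a group law on $E$. Write its normal bundle as $A=\mathcal O_E([p_1]+\dots+[p_8])$. Set $B=E$, and let $\mathcal X$ be the blow-up of $Q\times B$ along the curve
\[ Z=\{(-7t,t)\mid t\in B\}\subset E\times B. \]
Let $\mathcal D$ be the proper transform of $E\times B$. Each fiber of $(\mathcal X,\mathcal D)\to B$ is a del Pezzo surface of degree $7$ with a smooth anticanonical curve. The blow-down maps $\mathcal D$ isomorphically to $E\times B$, and the normal bundle of $\mathcal D$ is $\mathrm{pr}_E^*A\otimes\mathcal O(-Z)$.

Reparametrize $\mathcal D$ by $(x,t)\mapsto(x+t,t)$. The normal bundle is then the line bundle of the divisor
\[ \sum_{i=1}^8\{x+t=p_i\}-\{x+8t=0\}. \]
On $E\times\{t\}$ this divisor has degree $7$, and its sum in the group law is
\[ \sum_{i=1}^8(p_i-t)-(-8t)=\sum_{i=1}^8p_i. \]
Its linear equivalence class is thus independent of $t$. By the seesaw theorem, the normal bundle has the form $L_E\boxtimes L_B$. Multiplication by $8$ on $E$ has degree $64$, so restriction to $\{x\}\times B$ gives
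\[ \deg L_B=8-64=-56. \]

By Lemma \ref{torus}, there are $g,h\in\G(W_7)$ with $ghg^{-1}=\Phi_\partial^{56}h$. As $\Phi_\partial$ is central, it follows that $g^mhg^{-m}=\Phi_\partial^{56m}h$ for all $m$. \qed

\section{Proofs of Theorem \ref{main}(1) and Corollary \ref{fillings}}\label{proofs}

The proof combines two constructions. Lefschetz fibrations embed $W_7$ in a Milnor fiber. A power of the monodromy of a larger Milnor fiber then displaces it, which lets us cancel a commutator without changing the number of twists.

\subsection{Lefschetz Fibration Construction}

\begin{proposition}\label{embed}
Let $W=|\Sigma;e_1,\dots,e_\ell|$ satisfy $c_1(W)=0$, where $\Sigma$ has genus $g_0$ and $p$ boundary components. Suppose that $a\geq5$, $g_a\geq g_0+p$, and $b\geq\ell a$. Then $W\hookrightarrow M_{a,b}$. If $e_{\ell-1}=e_\ell$, the embedding can be chosen to take the twist along their matching sphere to a vanishing twist.
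\end{proposition}

\begin{proof}
By (L3), we can frame $\Sigma$ so that every $e_i$ has winding number zero.

\begin{claim}
There is an embedding of $\Sigma$ in the interior of $\Sigma_a$ which has connected complement and preserves the framings up to homotopy.
\end{claim}

\begin{claimproof}
Let $T$ be a connected surface of genus $g_a-g_0-p+1\geq1$ with $p+a$ boundary components. Glue $p$ of them to $\partial\Sigma$. The result is diffeomorphic to $\Sigma_a$. The only constraint on the boundary winding numbers of a framing of $T$ is the Poincar\'e--Hopf formula. Since $\chi(T)=\chi(\Sigma_a)-\chi(\Sigma)$, the framing of $\Sigma$ extends over $T$ with the same outer winding numbers as $\Sigma_a$. The two winding numbers on a handle of $T$ can be changed freely, leaving the boundary and the other handles alone. So we can also match the Arf invariant when it is defined. Theorem \ref{kawazumi} now gives the embedding.
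\end{claimproof}

Each $e_i$ is nonseparating in $\Sigma_a$. Indeed, if it separates $\Sigma$, then both sides meet $\partial\Sigma$ and are joined through $T$. By Theorem \ref{pcs}, $e_i=\gamma_i(v_1)$ for some $\gamma_i\in\Gamma_a$.

The product of the twists in the list $\mathbf v^a$ is the boundary twist of $\Sigma_a$, which is central. A list with central product is Hurwitz equivalent to its image under any element of the group generated by its twists \cite{Au}. To see this, note that centrality makes cyclic rotation a Hurwitz equivalence. Move the first curve to the end, applying its twist to all the others, and then rotate it back to the front. The effect is to apply that twist to the whole list.

By (L4), $M_{a,b}=|\Sigma_a;\mathbf v^b|$, and $\mathbf v^b$ begins with $\ell$ blocks $\mathbf v^a$. Replace the $i$-th block by $\gamma_i(\mathbf v^a)$, which begins with $e_i$. Then move the curves $e_i$ to the front by Hurwitz moves that change only the other curves and their vanishing paths. We obtain
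\[ M_{a,b}=|\Sigma_a;e_1,\dots,e_\ell,\dots|. \]
Since $T$ is connected and meets $\partial\Sigma_a$, the surface $\Sigma_a$ is obtained from $\Sigma$ by attaching $1$-handles. Hence $M_{a,b}$ is obtained from $W$ by attaching Weinstein handles.

For the last assertion, compose the embedding of $\Sigma$ with $\gamma_\ell^{-1}$, so that $e_{\ell-1}=e_\ell=v_1$. Leave the $(\ell-1)$-st block unchanged, and take both of these curves from its first two copies of $\mathbf v$. Their vanishing paths are not altered by the moves above. Their matching sphere is therefore a member of a distinguished basis, by (L4).
\end{proof}

\begin{corollary}\label{embed7}
If $a\geq6$ and $b\geq12a$, then $W_7\hookrightarrow M_{a,b}$.
\end{corollary}

\begin{proof}
The complement of an anticanonical curve has $c_1=0$. A generic anticanonical pencil containing that curve gives a Lefschetz fibration on $W_7$ whose fiber is a torus with $7$ boundary components. It has $\chi(W_7)+7=12$ critical points. Since $g_6=10\geq1+7$, Proposition \ref{embed} applies.
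\end{proof}

\subsection{Milnor Fibration Construction}\label{milnor}
Suppose that $a\geq 2$ divides $b$. Let $f=x^a+y^a+w^{2b}$, and let $M=M_{a,2b}$ be its Milnor fiber in the model of (M2). Write $\phi=\phi_f$, $\mu=\mu(f)$, and
\[ \sigma=\phi^b. \]
Then $\sigma$ is a positive word of length $b\mu$. By (M2), it has a representative which equals the involution
\[ \iota(x,y,w)=(x,y,-w) \]
outside an arbitrarily thin collar, and $\sigma^2$ is central in $\G(M)$.

\begin{lemma}\label{displace}
There is an embedding $M_{a,b}\hookrightarrow M$ which takes vanishing twists to vanishing twists and whose image $U$ is disjoint from $\iota(U)$.
\end{lemma}

\begin{proof}
Let $f_t=x^a+y^a+(w^2-t)^b$. Its critical values are $0$ and $(-t)^b$. For small $(t,\delta)$ with $\delta\neq0,(-t)^b$, consider
\[ M(t,\delta)=\{z \mid f(z)+\kappa(z)(f_t(z)-f(z)-\delta)=0,\ |z|\leq1\}. \]
This is a symplectic submanifold: it is a smooth complex hypersurface where $|z|\leq\frac13$, and it is $C^1$-close to $f^{-1}(0)$ elsewhere. The parameter set is connected, and $M(0,\delta)=M$. All these submanifolds are $\iota$-invariant and agree near their boundaries. Symplectic parallel transport therefore identifies each of them with $M$, equivariantly and relative to the boundary.

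Fix $t\neq0$. In the local coordinate $u=w^2-t$, the singularity of $f_t$ at $(0,0,\sqrt t)$ is $x^a+y^a+u^b$. Choose a small ball around this point that is disjoint from its image under $\iota$. For sufficiently small $\delta\ne0$, it meets $M(t,\delta)$ in a copy of $M_{a,b}$. Let $U$ be the transport of this copy to $M$. The assertion about vanishing twists is (M3).
\end{proof}

\begin{proposition}\label{absorb}
Let $P\in\G(M)$ be the image of a product of $c$ commutators in $\G(U)$. Then $\phi^{4bc}P$ is equal to a positive word of length $4bc\mu$.
\end{proposition}

\begin{proof}
Let $g,h$ be supported in $U$, and choose a representative of $\sigma$ equal to $\iota$ on $U$. Then $h'=\sigma h\sigma^{-1}$ is supported in $\iota(U)$, so it commutes with $g$. Consequently
\begin{align*}
[g,h]&=[g,hh'^{-1}]=[g,\,h\sigma h^{-1}\sigma^{-1}]\\
&=\bigl((gh)\sigma(gh)^{-1}\bigr)\,\bigl(g\sigma^{-1}g^{-1}\bigr)\;\sigma\;\bigl(h\sigma^{-1}h^{-1}\bigr).
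\end{align*}
Multiply each of the two conjugates of $\sigma^{-1}$ by the central element $\sigma^2$. This gives
\begin{equation}\label{four}
\sigma^4[g,h]=\bigl((gh)\sigma(gh)^{-1}\bigr)\,\bigl(g\sigma g^{-1}\bigr)\;\sigma\;\bigl(h\sigma h^{-1}\bigr),
\end{equation}
a positive word of length $4b\mu$. Since $\sigma^4=\phi^{4b}$ is central, we may multiply $c$ such identities.
\end{proof}

\subsection{Combining the Two Constructions}\label{combine}
Suppose that $a\geq6$ divides $b$ and that $b\geq12a$. By Corollary \ref{embed7}, we have $W_7\hookrightarrow U$. Let $P_m\in\G(M)$ be the image of the $56m$-th power of the fibered twist of $W_7$, where $m\geq0$. By Theorem \ref{commutator}, $P_m$ is a positive word of length $224m$, and $P_m^{-1}$ is a single commutator. Proposition \ref{absorb} shows that
\begin{equation}\label{long}
\phi^{4b}=(\phi^{4b}P_m^{-1})\,P_m \quad\text{is a positive word of length } 4b\mu+224m.
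\end{equation}

It remains to find $\phi^{4b}$ inside $\Phi_\partial$. Let $k\geq2b$, and deform $x^k+y^k+w^k$ to $q_1(x)+q_1(y)+q_2(w)$, where $q_1,q_2$ are monic of degree $k$ with small roots. Choose $q_1$ to have $\lfloor k/a\rfloor$ roots of multiplicity exactly $a$, and $q_2$ to have $\lfloor k/2b\rfloor$ roots of multiplicity exactly $2b$. The zero level then contains
\[ r=\lfloor k/a\rfloor^2\lfloor k/2b\rfloor\geq1 \]
singular points of type $x^a+y^a+w^{2b}$. By (M3), the monodromy of $F_k$ is $\phi_1\cdots\phi_rR$. Here the $\phi_i$ are the images of $\phi$ under $r$ disjoint embeddings $M\hookrightarrow F_k$, and $R$ is positive of length $(k-1)^3-r\mu$. The $\phi_i$ commute, so (M2) and \eqref{shuffle} give
\begin{equation}\label{blocks}
\Phi_\partial=\phi_1^k\cdots\phi_r^k\,R', \qquad |R'|=k(k-1)^3-kr\mu.
\end{equation}

Now take $a=6$ and $b=72$. If $k\geq4b=288$, we can substitute \eqref{long} for the factor $\phi_1^{4b}$ in \eqref{blocks}, and use the word of length $\mu$ for each remaining $\phi_i$. The total length is $k(k-1)^3+224m$. This proves Theorem \ref{main}(1). \qed

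\subsection{Proof of Corollary \ref{fillings}}
By \cite{AA}, the link of a homogeneous polynomial of degree $k$ is supported by the open book $OB(F_k,\Phi_\partial)$. A factorization of length $N$ gives a Weinstein filling, obtained from $F_k\times D^2$ by attaching $N$ three-handles along the spheres of the factorization. This filling admits a Stein structure \cite{CE}.

The domain $F_k$ is homotopy equivalent to a bouquet of $(k-1)^3$ two-spheres. The word constructed above contains every letter of $\phi_1\cdots\phi_rR$ unchanged, by \eqref{shuffle} and the third factor in \eqref{four}. So its spheres span $H_2(F_k;\mathbb Z)$. The filling is therefore $2$-connected, and it has the homotopy type of a $3$-complex. Hence it is homotopy equivalent to a bouquet of
\[ N-(k-1)^3=(k-1)^4+224m \]
three-spheres.
\smallskip

Now let $f$ be an isolated singularity on $\C^4$ of multiplicity at least $288$, and add to it a small generic homogeneous polynomial of degree $288$. By Bertini's theorem, the new hypersurface is smooth in the punctured Milnor ball of $f$, and its tangent cone at $0$ is the cone over a smooth surface of degree $288$. By rescaling and Gray's theorem, its link at $0$ is contactomorphic to the link of that cone. Its intersection with the Milnor sphere of $f$ is contactomorphic to the link of $f$. The region between the two spheres is a Stein cobordism. Gluing this fixed cobordism to the fillings above gives fillings of the link of $f$, and $b_3$ tends to infinity with $m$. \qed

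\section{The case of large $k$}\label{large}

We now show that a factorization can also be shortened by two letters at a time.

\subsection{The Square of a Vanishing Twist}

\begin{proposition}\label{square}
There are $a\geq6$, a multiple $b\geq12a$ of $a$, and a vanishing twist $\tau\in\G(M_{a,b})$ such that $\tau^2$ is a product of commutators in $\G(M_{a,b})$.
\end{proposition}

\begin{proof}
The del Pezzo surface of degree $6$ is a hyperplane section of both $(\CP^1)^3$ and the flag threefold. Theorem \ref{pencil} gives Oba's relation \cite[Theorem 1.1]{O2},
\begin{equation}\label{oba}
\tau_{V_1}\cdots\tau_{V_4}=\tau_{V_5}\cdots\tau_{V_{10}} \qquad\text{in }\G(W_6).
\end{equation}
We will enlarge $W_6$ so that these ten twists become conjugate.

\begin{claim}
For each $i$, there is a Lagrangian disk $\Delta_i\subset W_6$ with Legendrian boundary in $\partial W_6$ which meets $V_i$ transversely in one point.
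\end{claim}

\begin{claimproof}
The sphere $V_i$ is the vanishing cycle of a node in a pencil of affine surfaces. On a fiber close to the nodal one, use the squared distance from the node as plurisubharmonic function. A small sublevel set is the Milnor fiber of the node. Thus, after a deformation, $W_6$ is obtained from the disk cotangent bundle of $V_i$ by attaching Weinstein handles.

After a small Legendrian isotopy, the boundary circle of a cotangent fiber misses the attaching spheres, which have dimension at most one in a $3$-manifold. The Liouville flow then extends this fiber to a disk which is cylindrical at infinity. The symplectomorphisms induced by deformations preserve this property. So all ten disks can be placed in one sufficiently large domain in the completion of $W_6$.
\end{claimproof}

Perturb the disks so that their boundaries are disjoint, and attach a Weinstein $2$-handle along each $\partial\Delta_i$. The core closes $\Delta_i$ to a Lagrangian sphere $S_i$ meeting $V_i$ once. The cocores $C_i$ are disjoint, and $C_i$ meets $S_i$ once and misses the other $S_j$.

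Next attach nine Weinstein $1$-handles, with feet on $\partial C_i$ and $\partial C_{i+1}$ for $1\leq i\leq 9$. Joining the cocores by Lagrangian bands in these handles gives a disk $C$ with Legendrian boundary which meets each $S_i$ once. By (L1), the resulting domain has a Lefschetz fibration in which $\partial C$ is a curve $e$ on a page. Append $e$ twice to the list of vanishing cycles, and call the total space $W$.

The first new handle closes $C$ to a sphere $S$ meeting each $S_i$ once. By (L2), the second closes the cocore of the first to the matching sphere $S'$, which meets $S$ once. All these intersections are transverse. In each chain $V_i,S_i,S,S'$, consecutive twists are therefore conjugate in $\G(W)$. Relation \eqref{oba} becomes $4[\tau_{S'}]=6[\tau_{S'}]$ in the abelianization, so $\tau_{S'}^2$ is a product of commutators.

The domain $W_6$ is simply connected with $c_1=0$, and every new $2$-handle was attached along the boundary of a disk. Hence $H_1(W;\mathbb Z)$ is free, and $H_2(W;\mathbb Z)$ is generated by $H_2(W_6;\mathbb Z)$ and the Lagrangian spheres $S_i,S,S'$. The class $c_1(W)$ vanishes on these generators, so it is zero. For $a$ and $b/a$ large, Proposition \ref{embed} gives an embedding $W\hookrightarrow M_{a,b}$ taking $\tau_{S'}$ to a vanishing twist $\tau$.
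\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}
A Dehn twist acts on $H_2(F_k;\mathbb Q)$ as a reflection, whereas $\Phi_\partial$ is homotopic to the identity. Comparing determinants shows that every factorization has even length, as in \cite[Section 2.2]{Av}.
\smallskip

For the converse, fix $a,b,\tau$ as in Proposition \ref{square}, and write $\tau^2$ as a product of $c\geq1$ commutators. Use the notation of Section \ref{milnor}, and set $q=4bc+2$. By Proposition \ref{absorb}, $\phi^{4bc}\tau^2$ is a positive word of length $4bc\mu$. Since $\phi^{4bc}$ is central, the same holds with $\tau$ replaced by any conjugate.

By Lemma \ref{displace}, $\tau$ is a vanishing twist of $M$. Thus $\phi=\tau_0R_0$, where $\tau_0$ is conjugate to $\tau$ and $R_0$ is positive of length $\mu-1$. By \eqref{shuffle}, $\phi^2=\tau_0^2R_1$ with $R_1$ positive of length $2\mu-2$. It follows that
\[ \phi^q=(\phi^{4bc}\tau_0^2)\,R_1 \]
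is a positive word of length $q\mu-2$. By \eqref{long}, $\phi^q$ is also a positive word of length $q\mu+224m$ for every $m\geq0$.

The factorization \eqref{blocks} contains
\[ s=\lfloor k/a\rfloor^2\lfloor k/2b\rfloor\lfloor k/q\rfloor \]
nonoverlapping subwords of the form $\phi_i^q$. Lengthen one of them and shorten $j$ of the others. This factors $\Phi_\partial$ into
\[ k(k-1)^3+224m-2j \]
right-handed Dehn twists, for any $m\geq0$ and $0\leq j\leq s-1$. The number $k(k-1)^3$ is even. So, once $s\geq112$, these lengths include every even integer $N\geq k(k-1)^3-2(s-1)$.

Finally, $s/k^4$ tends to $1/(2a^2bq)$ as $k\to\infty$. Taking $\epsilon=1/(2a^2bq)$, we have $s\geq112$ and $2(s-1)\geq\epsilon k(k-1)^3$ for all sufficiently large $k$. \qed

\end{document}
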